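\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newcommand{\nc}{\newcommand}
\nc{\slt}{\mathfrak{sl}_2}
\nc{\slth}{\widehat{\slt}}
\nc{\g}{\mathfrak{g}}
\nc{\h}{\mathfrak{h}}
\nc{\n}{\mathfrak{n}}
\nc{\C}{\mathbb C}
\nc{\Z}{\mathbb Z}
\nc{\la}{\lambda}
\nc{\al}{\alpha}
\nc{\om}{\omega}
\nc{\ve}{\varepsilon}
\nc{\T}{\otimes}
\nc{\U}{{\mathrm U}}
\nc{\ad}{\mathop{\rm ad}\nolimits}
\nc{\ev}{{\mathrm{ev}}}
\nc{\bl}{{\bf l}}
\nc{\bx}{{\bf x}}
\nc{\bn}{{\bf n}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]

\title[Fusion products in rank two]
{Fusion products in rank two and the affine fusion conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the fusion product of integrable irreducible representations
of the affine Lie algebra $\slth$ depends on the evaluation points. Six
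modules give a continuous family of non-isomorphic fusion products, and for
twelve modules even the character changes. This disproves a conjecture of
B.~Feigin and E.~Feigin for every affine Kac-Moody algebra. The proof uses a
single edge of the Dynkin diagram and applies equally to $\mathfrak{sl}_3$,
$\mathfrak{sp}_4$ and $G_2$. As a consequence, $\slt$ is the only
indecomposable symmetrizable Kac-Moody algebra for which fusion products of
integrable irreducible modules do not depend on the points.
\end{abstract}
\maketitle

\section*{Introduction}
The purpose of this paper is to decide for which Kac-Moody algebras the
fusion product of integrable irreducible representations is independent of
the evaluation points. The answer is that this happens only for $\slt$. In
particular it does not happen for $\slth$. We begin with the definition.

Let $V_1,\ldots,V_n$ be modules over a Lie algebra $\g$ with cyclic vectors
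$v_1,\ldots,v_n$, and let $Z=(z_1,\ldots,z_n)$ be distinct complex numbers.
The algebra $\g[u]=\g\T\C[u]$ acts on the tensor product
$V_1(z_1)\T\ldots\T V_n(z_n)$ of evaluation modules, which is generated by
$v=v_1\T\ldots\T v_n$. The degree in $u$ gives a filtration
\begin{equation}
\label{deffus}
F_e=\U(\g[u])_{\le e}\cdot v.
\end{equation}
The graded $\g[u]$-module $\bigoplus_e F_e/F_{e-1}$ is the fusion product
$V_1(z_1)*\ldots*V_n(z_n)$ of Feigin and Loktev \cite{FL}. For an irreducible
highest weight module the cyclic vector is always the highest weight vector.
Conjecture 1.8 of \cite{FL} says that for a simple Lie algebra $\g$ the
fusion product does not depend on $Z$. This is known for
\begin{itemize}
\item two factors;
\item $\g=\slt$ and any number of irreducible modules (see \cite{FL},
\cite{FF1});
\item Kirillov-Reshetikhin modules (see \cite{AK}, \cite{DK}, \cite{N});
\item several families of Demazure modules (see \cite{CL}, \cite{FoL},
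\cite{CV}, \cite{D}).
\end{itemize}
For simple Lie algebras of rank two, products of two irreducible modules are
studied in \cite{BK}, and some triples of $\mathfrak{sl}_3$-modules in
\cite{KR}. The general question is listed as open in \cite{KM}.

B.~Feigin and E.~Feigin \cite{FF} studied the fusion product of two
integrable irreducible $\slth$-modules and proposed it as the first example
of a double affine Demazure module. To obtain further examples they
conjectured that the fusion product of any number of integrable modules over
an affine Kac-Moody algebra is independent of $Z$
(\cite[Conjecture 3.1]{FF}).

We show that this conjecture fails already for $\slth$. Let $L_{j,k}$ be the
integrable irreducible $\slth$-module of level $k$ and $\slt$-highest weight
$j$. We prove that the isomorphism class of
\begin{equation}
\label{example}
L_{3,6}(z_1)*L_{0,3}(z_2)*L_{3,3}(z_3)*L_{1,5}(z_4)*L_{4,5}(z_5)*L_{1,2}(z_6)
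\end{equation}
determines the number
$$\frac{z_1-z_4}{z_2-z_4}$$
(Theorem \ref{six}). If each of the six modules is taken twice, then the
character of the fusion product also depends on $Z$: it is not the generic
one when the two copies of each module are placed at opposite points
(Theorem \ref{twelve}). Both theorems are proved for an arbitrary
symmetrizable Kac-Moody algebra whose Dynkin diagram has an edge. For
$\mathfrak{sl}_3$ the six highest weights are $2\rho+\al$, where $\al$ runs
over the roots. Since only two adjacent vertices are involved, rank two is
the decisive case, and together with the theorem of \cite{FL} for $\slt$ it
gives a complete answer (Corollary \ref{class}).

Let us describe the approach. We find the exact position in the filtration
$(\ref{deffus})$ of one vector $w_T$, which is a tensor product of extremal
vectors. For the upper bound we use a rational curve in the flag variety. It
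converts symmetric polynomials into elements of $\U(\g[u])$. In this way we
construct two elements $g_1,g_2$ of the same degree $D+1$, independent of $Z$,
such that
$$g_1v\equiv(z_1-z_4)w_T,\qquad g_2v\equiv(z_2-z_4)w_T \pmod{F_D}.$$
For the lower bound we use products of determinants. Our six weights are
indexed by the permutations of $(0,1,2)$. The three even permutations and the
three odd ones have the same projections to the coordinate axes. For this
reason two different products of determinants have the same leading term.
Their difference vanishes on $F_D$ and not on $w_T$. So $g_1v$ and $g_2v$ are
nonzero proportional vectors of the fusion product, and their ratio depends
on $Z$.

Several of the tools have earlier sources. The curve is a based map of the
kind described in \cite{FKMM}. The determinants are the usual level one
sections on the Beilinson-Drinfeld Grassmannian (see \cite{DFF}), and the
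passage to higher levels through tensor products of level one objects is
used in \cite{FF}. Removing one point at a time by a vanishing polynomial
follows the pattern of \cite{GP} and \cite[Section 2.1]{FL}. Two sets with
equal projections are called a switching component in discrete tomography
(see \cite{G}).

Two questions are not settled here. We do not claim that six is the least
possible number of factors. Our examples also say nothing about products of
vacuum modules $L_{0,k}$ alone.

The paper has three sections.

In Section $1$ we attach to an edge of the Dynkin diagram a matrix
representation and a rational curve.

In Section $2$ we use them to construct vectors and linear functionals with
controlled degrees.

In Section $3$ we specialize to the six weights and prove the two theorems.

\section{Integrable modules}
This section fixes the notation and prepares two constructions used later.
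Our reference for Kac-Moody algebras is \cite{K}.

Let $\g=\n^-\oplus\h\oplus\n^+$ be a symmetrizable Kac-Moody algebra with
linearly independent simple roots $\al_\iota$, simple coroots
$\al_\iota^\vee$, simple reflections $\sigma_\iota$ and Chevalley generators
$f_\iota\in\n^-$. For a dominant integral weight $\la$ let $L(\la)$ be the
irreducible module with highest weight vector $v_\la$. We use two standard
facts. The Lie algebra $\n^-$ is defined by the Serre relations
(\cite[Theorem 9.11]{K}). As an $\n^-$-module $L(\la)$ is generated by $v_\la$
with the defining relations $f_\iota^{\la(\al_\iota^\vee)+1}v_\la=0$
(\cite[Corollary 10.4]{K}).

Throughout the paper $0$ and $1$ are two adjacent vertices of the Dynkin
diagram. We set
$$m=-\al_0(\al_1^\vee)\ge 1,\qquad i=\la(\al_0^\vee),\qquad
j=\la(\al_1^\vee),\qquad k=i+j.$$
For $\g=\slth$ one has $m=2$ and $L(\la)=L_{j,k}$. Writing $f^{(r)}=f^r/r!$,
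we put
$$v'_\la=f_1^{(j+mi)}f_0^{(i)}v_\la.$$
This vector spans the weight space of the extremal weight
$$\sigma_1\sigma_0\la=\la-i\al_0-(j+mi)\al_1.$$

Let $N=m+2$, let $\ve_1,\ldots,\ve_N$ be the standard basis of $\C^N$ and let
$E_{ab}$ be the matrix units. Set $W_0=\Lambda^2\C^N$, $W_1=\C^N$ and
$$\om_0=\ve_1\wedge\ve_2,\quad \om_0'=\frac{\ve_2\wedge\ve_N}{(m-1)!},\qquad
\om_1=\ve_1,\quad \om_1'=\ve_2.$$

\begin{lem}
\label{matrix}
The formulas
$$f_0\mapsto E_{32},\qquad f_1\mapsto E_{21}+\sum_{r=3}^{N-1}E_{r+1,r},\qquad
f_\iota\mapsto 0\quad(\iota\ne 0,1)$$
define an action of $\n^-$ on $\C^N$. For each dominant integral $\la$ there
is a homomorphism of $\n^-$-modules
$\pi_\la:L(\la)\to W_0^{\T i}\T W_1^{\T j}$ such that
$$\pi_\la(v_\la)=\om_0^{\T i}\T\om_1^{\T j},\qquad
\pi_\la(v'_\la)=(\om'_0)^{\T i}\T(\om'_1)^{\T j}.$$
\end{lem}
\begin{proof}
For these matrices $f_0^2=f_0f_1f_0=0$, so $(\ad f_0)^2f_1=0$. We also have
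$f_0f_1^2=f_1^mf_0=0$, so $(\ad f_1)^{m+1}f_0=0$. Hence the Serre relations
hold. Next,
$$f_1\om_0=f_0^2\om_0=0,\qquad f_0\om_1=f_1^2\om_1=0.$$
Therefore $\om_0^{\T i}\T\om_1^{\T j}$ satisfies the defining relations of
$L(\la)$, which gives $\pi_\la$. The image of $f_0^{(i)}v_\la$ is
$(f_0\om_0)^{\T i}\T\om_1^{\T j}$. The last formula now follows from
$f_1^{(m)}f_0\om_0=\om_0'$, $f_1\om_1=\om_1'$ and $f_1\om_0'=0$,
$f_1\om_1'=0$.
\end{proof}

We now construct the curve. Let $\n\subset\n^-$ be the subalgebra generated
by $f_0$ and $f_1$, and let $\n=\bigoplus_{r\ge 1}\n_r$ be its grading by
height. We allow series which are infinite with respect to the height, both
in $\n$ and in the modules. Set $\mathcal O=\C[s,(1-s)^{-1}]$.

\begin{lem}
\label{birk}
There is a series $X(s)=\sum_{r\ge 1}X_r$ with $X_r\in\n_r\T\mathcal O$,
$$X_1=\frac{s}{1-s}f_0+sf_1,\qquad X(0)=0,$$
such that
\begin{equation}
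\label{fact}
\exp X=\exp(Y_0)\exp\Bigl(\frac{s}{1-s}f_0\Bigr)=\exp(Y_1)\exp(sf_1),
\end{equation}
where $Y_0$ is regular at $s=1$ and $Y_1$ is regular at $s=\infty$.
\end{lem}
\begin{proof}
Define $Y_0$ and $Y_1$ by $(\ref{fact})$. Their components of height one are
$sf_1$ and $\frac{s}{1-s}f_0$, and these are regular at the required points.
By the Campbell-Hausdorff formula, the component of height $r>1$ of each of
$Y_0,Y_1$ is the sum of $X_r$ and an element of $\n_r\T\mathcal O$ determined
by $X_1,\ldots,X_{r-1}$. So the conditions prescribe the principal parts of
$X_r$ at $1$ and at $\infty$ and its value at $0$. Such an $X_r$ exists by
the partial fraction decomposition.
\end{proof}

A weight of $\U(\n)v_\la$ has the form $\la-x_0\al_0-x_1\al_1$. We call the
number $x=x_1-mx_0$ its \emph{charge}. One has
$$\sigma_1(\la-x_0\al_0-x_1\al_1)=\la-x_0\al_0-(j-x)\al_1,$$
and this is again a weight of $L(\la)$. Therefore
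\begin{equation}
\label{edge}
x\le j,\qquad\text{and}\qquad x_0\le i\ \text{ if }\ x=j.
\end{equation}

\begin{prop}
\label{curve}
There are series $\eta_0,\ldots,\eta_k$ of weight vectors of $L(\la)$ such
that
\begin{equation}
\label{eta}
(1-s)^i\exp(X(s))\,v_\la=\sum_{l=0}^k s^l\eta_l.
\end{equation}
Here $\eta_0=v_\la$, all weights of $\eta_l$ have charge at most $\min(l,j)$,
and the component of $\eta_k$ of weight $\sigma_1\sigma_0\la$ is $v'_\la$.
\end{prop}
\begin{proof}
Since $f_0^{i+1}v_\la=f_1^{j+1}v_\la=0$, formula $(\ref{fact})$ shows that
$\exp(X)v_\la$ has a pole of order at most $i$ at $s=1$ and of order at most
$j$ at $s=\infty$. So the left hand side of $(\ref{eta})$ is a polynomial of
degree at most $k$.

Because $X(0)=0$, we have $\eta_0=v_\la$, and each weight component of
$\eta_l$ is a combination of products of at most $l$ root vectors of $\n$
applied to $v_\la$. The vector $f_1$ raises the charge by one. The other root
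vectors of $\n$ do not raise it, since $\sigma_1$ permutes the positive roots
different from $\al_1$. With $(\ref{edge})$ this gives the bound on the
charges.

A product of fewer than $k$ elements of $\n$ applied to $\pi_\la(v_\la)$ is a
sum of tensors in each of which some factor is still $\om_0$ or $\om_1$. Such
a sum has no component along $\pi_\la(v'_\la)$. Hence for $l<k$ the series
$\eta_l$ has no component of weight $\sigma_1\sigma_0\la$. It remains to
compute this component of $(\ref{eta})$ at $s=1$. By $(\ref{fact})$ the value
at $s=1$ is $\exp(Y_0(1))f_0^{(i)}v_\la$. Only the part of $\exp(Y_0(1))$
whose weight is a multiple of $\al_1$ contributes, and this part is
$\exp(f_1)$. We obtain $f_1^{(j+mi)}f_0^{(i)}v_\la=v'_\la$.
\end{proof}

\section{Vectors and functionals}
Let $\la_1,\ldots,\la_n$ be dominant integral weights and let $i_c,j_c,k_c$ be
the numbers attached to $\la_c$. We consider the module
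$$V=L(\la_1)(z_1)\T\ldots\T L(\la_n)(z_n)$$
with its cyclic vector $v$ and the filtration $(\ref{deffus})$. The vector
space $V$ itself does not depend on $Z$. Since $\n^+[u]$ kills $v$ and $\h[u]$
acts on $v$ by scalars,
\begin{equation}
\label{nminus}
F_e=\U(\n^-[u])_{\le e}\cdot v.
\end{equation}
For $T\subset\{1,\ldots,n\}$ we denote by $v_T\in V$ the tensor product of
the vectors $v'_{\la_c}$, $c\in T$, and $v_{\la_c}$, $c\notin T$.

\subsection{Symmetric polynomials}
Fix a subset $T$ and set
$$I=\sum_{c\in T}i_c,\qquad J=\sum_{c\in T}j_c,\qquad K=I+J.$$
The weight of $v_T$ is
\begin{equation}
\label{weight}
\mu=\sum_{c=1}^n\la_c-I\al_0-(J+mI)\al_1.
\end{equation}
A \emph{labelling} is a collection of integers
$(\bl,\bx)=(l_c,x_c)_{1\le c\le n}$ such that
\begin{gather*}
0\le l_c\le k_c,\qquad x_c\le\min(l_c,j_c),\qquad x_c=0\text{ if }l_c=0,\\
\sum_c l_c=K,\qquad \sum_c x_c=J.
\end{gather*}
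There are finitely many labellings, and their set depends on $T$ only through
$I$ and $J$. Let $\eta_{c,l}$ be the series of Proposition \ref{curve} for
$\la_c$, and let $\eta_{c,l,x}$ be its part of charge $x$. We denote by
$\eta_{\bl,\bx}\in V$ the component of weight $\mu$ of
$\bigotimes_c\eta_{c,l_c,x_c}$.

The \emph{labelling of $T$} is given by $(l_c,x_c)=(k_c,j_c)$ for $c\in T$ and
$(l_c,x_c)=(0,0)$ for $c\notin T$. For this labelling
\begin{equation}
\label{target}
\eta_{\bl,\bx}=v_T.
\end{equation}
Indeed, the factors with $c\notin T$ are $v_{\la_c}$. By $(\ref{edge})$, each
weight of a factor with $c\in T$ has $x_0\le i_c$. The total weight is $\mu$
only if all these inequalities are equalities, that is, if the weights are
$\sigma_1\sigma_0\la_c$. Now $(\ref{target})$ follows from Proposition
\ref{curve}.

Consider the graded ring
$$\mathcal P=\C[z_1,\ldots,z_n;P_1,P_2,\ldots;Q_1,Q_2,\ldots],$$
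where $\deg z_c=1$ and $\deg P_r=\deg Q_r=r$. The \emph{value}
$\Phi(\bl,\bx)\in\C[z_1,\ldots,z_n]$ of $\Phi\in\mathcal P$ at a labelling is
obtained by the substitution
$$P_r=\sum_c l_cz_c^r,\qquad Q_r=\sum_c x_cz_c^r.$$
We set
$$\Xi(\Phi)=\sum_{(\bl,\bx)}\Phi(\bl,\bx)\,\eta_{\bl,\bx}\in V,$$
the sum being taken over all labellings.

\begin{prop}
\label{oper}
Let $\Phi\in\mathcal P$ be homogeneous of degree $e$. There is an element
$g\in\U(\g[u])$ of degree $e$, independent of $Z$, such that
$$\Xi(\Phi)\in gv+F_{e-1}\quad\text{for all }Z.$$
In particular $\Xi(\Phi)\in F_e$.
\end{prop}
\begin{proof}
Suppose first that $\Phi$ involves only the variables $P_r$. Then
$\Phi(\bl,\bx)$ is the value of a fixed symmetric polynomial of degree $e$ in
$K$ variables at the multiset which contains each $z_c$ exactly $l_c$ times.
Let $s(u)=s_0+s_1u+\ldots+s_eu^e$, where the $s_r$ are formal variables, and
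set
$$G=\exp\bigl(X(s(u))\bigr)\exp\bigl(\al_0^\vee\T\log(1-s(u))\bigr).$$
Here $X(s)$ is expanded at $s=0$. By $(\ref{eta})$,
$$Gv=\bigotimes_{c=1}^n\ \sum_{l=0}^{k_c}s(z_c)^l\eta_{c,l}.$$
Take the coefficient of $s_{r_1}\cdots s_{r_K}$ in $G$, and then its
component of weight $\mu-\sum_c\la_c$. This is an element of $\U(\g[u])$ of
degree $r_1+\ldots+r_K$ which does not depend on $Z$. It sends $v$ to
$$\sum_{(\bl,\bx)}m_{r_1,\ldots,r_K}(\bl)\,\eta_{\bl,\bx},$$
where $m_{r_1,\ldots,r_K}(\bl)$ is the value of the monomial symmetric
polynomial at the multiset above. Taking linear combinations we obtain
$\Xi(\Phi)=gv$.

Now choose $h\in\h$ with $\al_1(h)=1$ and $\al_0(h)=-m$. It acts on a vector
of $L(\la_c)$ of charge $x$ by the scalar $\la_c(h)-x$. Hence
$$\Xi(Q_r\Phi)=\Bigl(\sum_c\la_c(h)z_c^r-h\T u^r\Bigr)\Xi(\Phi).$$
So if $g$ works for $\Phi$, then $-(h\T u^r)g$ works for $Q_r\Phi$, and $0$
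works for $z_c\Phi$. The proposition follows by linearity.
\end{proof}

We next construct polynomials which vanish at all labellings but one. A
\emph{schedule} is a linear order on $\{1,\ldots,n\}$ together with a set of
\emph{marked} indices, which is contained either in $T$ or in the complement
of $T$. For $a\in T$ and $b\notin T$ we define
\begin{equation}
\label{cost}
d(a,b)=
\begin{cases}
k_b,&\text{if $a$ precedes $b$ and $a$ is not marked},\\
i_a+j_b,&\text{if the earlier of $a,b$ is marked},\\
k_a,&\text{if $b$ precedes $a$ and $b$ is not marked}.
\end{cases}
\end{equation}

\begin{prop}
\label{sched}
For each schedule there is a homogeneous $\Phi\in\mathcal P$ whose value at
the labelling of $T$ is
$$\prod_{a\in T,\ b\notin T}(z_a-z_b)^{d(a,b)}$$
and whose value at every other labelling is zero.
\end{prop}
\begin{proof}
We will use the following observation. Let $\nu_a=\gamma l_a+\gamma'x_a+
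\gamma_a$, $1\le a\le n$, where $\gamma,\gamma',\gamma_a$ are fixed integers.
The number $M=\sum_a\nu_a$ is the same for all labellings. Assume that
$M\ge 0$. Each power sum $\sum_a\nu_az_a^r$ is the value of a fixed element of
$\mathcal P$ of degree $r$. By Newton's formulas, for each index $c$ there is
an element $E_c\in\mathcal P$ of degree $M$ whose value is
\begin{equation}
\label{slice}
\prod_{a=1}^n(z_c-z_a)^{\nu_a}
\end{equation}
at every labelling with all $\nu_a\ge 0$. This value is zero unless
$\nu_c=0$.

We go through the indices $c$ in the given order and choose one factor $E_c$
for each of them. The word \emph{earlier} refers to the indices preceding
$c$. The numbers $\nu_a$ are defined as follows.
\begin{enumerate}
\item $c\notin T$ is not marked. Put $\nu_a=l_a-k_a$ for earlier unmarked
$a\in T$, put $\nu_a=l_a-j_a$ for earlier marked $a\in T$, and put $\nu_a=l_a$
otherwise.
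\item $c\in T$ is not marked. Put $\nu_a=-l_a$ for earlier unmarked
$a\notin T$, put $\nu_a=j_a-l_a$ for earlier marked $a\notin T$, and put
$\nu_a=k_a-l_a$ otherwise.
\item $c\in T$ is marked. Put $\nu_a=-x_a$ for earlier $a\notin T$, and put
$\nu_a=j_a-x_a$ otherwise.
\item $c\notin T$ is marked. Put $\nu_a=l_a-x_a-i_a$ for earlier $a\in T$, and
put $\nu_a=l_a-x_a$ otherwise.
\end{enumerate}
In these four cases the condition $\nu_c=0$ reads
\begin{equation}
\label{forced}
l_c=0,\qquad l_c=k_c,\qquad x_c=j_c,\qquad x_c=l_c
\end{equation}
respectively. Suppose that a labelling satisfies $(\ref{forced})$ for all
earlier indices. Then all $\nu_a$ are nonnegative. This follows from the
inequalities $0\le l_a\le k_a$ and $x_a\le\min(l_a,j_a)$, and from the fact
that $l_a=0$ implies $x_a=0$. In cases (3) and (4) we also use that the
indices on the other side of $T$ are not marked. The labelling of $T$
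satisfies all conditions $(\ref{forced})$, so $M\ge 0$ and $E_c$ is defined.
By induction, $\Phi=\prod_cE_c$ vanishes at each labelling which violates one
of the conditions $(\ref{forced})$.

Let a labelling satisfy all these conditions. One of the two sides of $T$ has
no marked indices. So either $l_c=0$ for all $c\notin T$, or $l_c=k_c$ for all
$c\in T$. Since $\sum l_c=K$, both statements hold. Then $x_c=0$ for
$c\notin T$, and $\sum x_c=J$ gives $x_c=j_c$ for $c\in T$. Thus we have the
labelling of $T$.

It remains to evaluate $(\ref{slice})$ at this labelling. In each case
$\nu_a=0$ when $a$ and $c$ are on the same side of $T$. Let $a\in T$ and
$b\notin T$. If the earlier of the two is not marked, then its factor
contains $z_a-z_b$ to the power $k_b$ or $k_a$ as in $(\ref{cost})$, and the
factor of the later one does not contain $z_a-z_b$. If the earlier one is
marked, then $E_a$ contributes the exponent $j_b$ and $E_b$ contributes the
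exponent $i_a$. So $\Phi$ has the required value up to a sign.
\end{proof}

\subsection{Determinants}
Let $\bn=(n_0,n_1,n'_0,n'_1)$ be nonnegative integers and set
$$D(\bn)=n'_0(n_0+n_1)+n'_1n_1.$$
Let $S=S_0\sqcup S_1$ be a set of indices with $|S_0|=n_0+n'_0$ and
$|S_1|=n_1+n'_1$, and let $z_c$, $c\in S$, be distinct numbers. We consider
the $\n^-[u]$-module
$$W_S=\bigotimes_{c\in S_0}W_0(z_c)\T\bigotimes_{c\in S_1}W_1(z_c).$$
For $R\subset S$ let $\om_R\in W_S$ be the tensor product which has $\om'_0$
or $\om'_1$ in the places $c\in R$ and $\om_0$ or $\om_1$ in the other places.
We write $\om$ for $\om_\emptyset$.

\begin{lem}
\label{layer}
There is a linear functional $\theta$ on $W_S$ with the following properties.
\begin{enumerate}
\item If $g\in\U(\n^-[u])$ has degree $e$, then $\theta(g\om)$ is a
homogeneous polynomial in the $z_c$ of degree $e-D(\bn)$, and is zero if this
number is negative. The polynomial is symmetric in the variables from $S_0$
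and in the variables from $S_1$, and is determined by $g$ and $\bn$.
\item If $|R|\ne n'_0+n'_1$, then $\theta(\om_R)=0$.
\item If $|R\cap S_0|=n'_0$ and $|R\cap S_1|=n'_1$, then
$$\theta(\om_R)=\prod(z_a-z_b)^{-1},$$
where the product is over all pairs $a\in R$, $b\in S\setminus R$ except those
with $a\in S_1$, $b\in S_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\delta_r$ be the number of times $\ve_r$ occurs in $\om_R$ for $R$ as in
(3). Thus
$$\delta_1=n_0+n_1,\qquad \delta_2=n_0+n'_0+n'_1,\qquad \delta_N=n'_0,$$
and the other $\delta_r$ are zero. The space $H=\bigoplus_r\C^{\delta_r}$ has
dimension $2|S_0|+|S_1|$. Let $\ev_z:\C^N\to H$ send $\ve_r$ to the vector
$(1,z,\ldots,z^{\delta_r-1})$ of the $r$-th summand. We extend $\ev_z$ to
exterior squares. Order $S$ so that $S_0$ comes first, and define
$$\theta\Bigl(\bigotimes_c y_c\Bigr)=\mathrm{const}\cdot
\frac{\bigwedge_c\ev_{z_c}(y_c)}{\prod_{a<b}(z_a-z_b)^{\varrho(a,b)}}
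\in\Lambda^{\dim H}H=\C.$$
Here $\varrho(a,b)=2$ if $a,b\in S_0$, and $\varrho(a,b)=1$ otherwise. A
transposition inside $S_0$ preserves the numerator and the denominator, and a
transposition inside $S_1$ changes the sign of both. So $\theta$ does not
depend on the orders chosen in $S_0$ and $S_1$.

On a tensor product of basis vectors the numerator is zero unless each
$\ve_r$ occurs $\delta_r$ times. In the latter case it is, up to sign, a
product of Vandermonde determinants, one for each $r$. The vector $\ve_1$
occurs $|S|-|R|$ times in $\om_R$, which proves (2).

For $R$ as in (3), the exponent of $z_a-z_b$ in the numerator is the number of
basis vectors common to the places $a$ and $b$. The vectors
$\om_0,\om_1,\om'_0,\om'_1$ involve the sets of indices $\{1,2\}$, $\{1\}$,
$\{2,N\}$, $\{2\}$. So the exponent is $\varrho(a,b)-1$ for the pairs listed
in (3), and $\varrho(a,b)$ for all other pairs. This gives (3) up to a nonzero
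constant. By symmetry the constant does not depend on $R$, and we normalize it
to be $1$.

We prove (1). The algebra $\U(\n^-[u])$ is spanned by the coefficients of the
products
$$G(u)=\exp(t_1f_{\iota_1}\T u^{r_1})\cdots\exp(t_Mf_{\iota_M}\T u^{r_M}),$$
where $t_1,\ldots,t_M$ are formal variables. The numerator of $\theta(G\om)$
is the determinant with the columns
$$\ev_{z_c}\bigl(G(z_c)\ve_1\bigr),\ c\in S,\qquad
\ev_{z_c}\bigl(G(z_c)\ve_2\bigr),\ c\in S_0.$$
At $z_a=z_b$ it has $\varrho(a,b)$ pairs of equal columns, so it is divisible
by $(z_a-z_b)^{\varrho(a,b)}$. Hence $\theta(g\om)$ is a polynomial, and it
has the stated symmetry. All nonzero values of $\theta$ on products of basis
vectors are homogeneous of the same degree, which is $-D(\bn)$ by (3). The
coordinates of $g\om$ are homogeneous of degree $e$. This proves (1).
\end{proof}

\section{Fusion products}
\subsection{The six weights}
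We number the permutations of $(0,1,2)$ as follows:
\begin{gather*}
\xi_1=(0,1,2),\qquad \xi_2=(1,2,0),\qquad \xi_3=(2,0,1),\\
\xi_4=(0,2,1),\qquad \xi_5=(1,0,2),\qquad \xi_6=(2,1,0).
\end{gather*}
The first three are even and the last three are odd. We write
$\xi_c=(\xi_c^1,\xi_c^2,\xi_c^3)$. Fix integers $p,q\ge 2$, and let
$\la_1,\ldots,\la_6$ be any dominant integral weights with
\begin{equation}
\label{weights}
\la_c(\al_0^\vee)=i_c=p+\xi_c^2-\xi_c^1,\qquad
\la_c(\al_1^\vee)=j_c=q+\xi_c^3-\xi_c^2.
\end{equation}
For $p=q=2$ the pairs $(i_c,j_c)$ are
$$(3,3),\quad(3,0),\quad(0,3),\quad(4,1),\quad(1,4),\quad(1,1),$$
and for $\slth$ we get the modules in $(\ref{example})$.

We treat two cases at the same time. In the first case $n=6$ and the indices
are $1,\ldots,6$. In the second case $n=12$ and each index $c$ has a twin
$\bar c$, with $\xi_{\bar c}=\xi_c$ and $\la_{\bar c}=\la_c$.

A set $T$ of three indices is called a \emph{transversal} if the $\xi_c$,
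$c\in T$, are the three even permutations or the three odd ones. We call $T$
even or odd accordingly. There are two transversals for $n=6$ and sixteen for
$n=12$. Everything below rests on the following property: for each
$\kappa\in\{1,2,3\}$ and $\ell\in\{0,1,2\}$, a transversal contains exactly
one index $c$ with $\xi_c^\kappa=\ell$. We denote the corresponding number
$z_c$ by $\zeta^\kappa_\ell(T)$, and the collection of these nine numbers by
$\zeta(T)$. For every transversal $I=3p$ and $J=3q$, so all the vectors $v_T$
have the same weight $\mu$.

For $a\in T$ and $b\notin T$ we write $(A,B,C)=\xi_b-\xi_a$ and set
\begin{equation}
\label{defo}
o(a,b)=k_a+C-\max(1,A,B,C).
\end{equation}

\begin{prop}
\label{func}
The number $D=\sum_{a\in T,\ b\notin T}o(a,b)$ is the same for all
transversals. Put
$$w_T=\prod_{a\in T,\ b\notin T}(z_a-z_b)^{o(a,b)}\cdot v_T.$$
There are linear functionals $\Theta_T$ on $V$, one for each transversal, with
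the following properties.
\begin{enumerate}
\item $\Theta_T(w_T)=1$, and $\Theta_T(w_{T'})=0$ for transversals $T'\ne T$.
\item For each $g\in\U(\n^-[u])$ of degree $e$ there is a homogeneous
polynomial $G_g(Z,\zeta)$ of degree $e-D$, zero if $e<D$, such that
$$\Theta_T(gv)=G_g(Z,\zeta(T))\quad\text{for all transversals }T.$$
\end{enumerate}
\end{prop}
\begin{proof}
Fix $T$. Let $(\phi^1,\phi^2,\phi^3)=(0,p,p+q)$ and set
$$\tilde\xi_c^\kappa=
\begin{cases}
\xi_c^\kappa+\phi^\kappa,& c\in T,\\
\xi_c^\kappa+\phi^\kappa-1,& c\notin T.
\end{cases}$$
For $r\in\Z$ we define the $r$-th \emph{layer} $S(r)=S_0(r)\sqcup S_1(r)$ by
$$S_0(r)=\{c:\ \tilde\xi_c^1\le r<\tilde\xi_c^2\},\qquad
S_1(r)=\{c:\ \tilde\xi_c^2\le r<\tilde\xi_c^3\}.$$
An index $c$ lies in $i_c$ of the sets $S_0(r)$ and in $j_c$ of the sets
$S_1(r)$. So the maps of Lemma \ref{matrix} give a homomorphism of
$\n^-[u]$-modules
$$\pi:V\to\bigotimes_rW_{S(r)},\qquad \pi(v)=\bigotimes_r\om,\qquad
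\pi(v_{T'})=\bigotimes_r\om_{T'\cap S(r)}.$$
Let $\bn(r)$ consist of the numbers
$$n_0=|S_0(r)\setminus T|,\quad n_1=|S_1(r)\setminus T|,\quad
n'_0=|S_0(r)\cap T|,\quad n'_1=|S_1(r)\cap T|.$$
Each of them is a difference of two numbers of the form
$\#\{c\in T:\xi_c^\kappa\le\ell\}$, or of the form
$\#\{c\notin T:\xi_c^\kappa\le\ell\}$. Hence $\bn(r)$ does not depend on the
transversal. Let $\theta_r$ be the functional of Lemma \ref{layer} for $S(r)$
and $\bn(r)$, and set
$$\Theta_T=\Bigl(\bigotimes_r\theta_r\Bigr)\circ\pi.$$

By Lemma \ref{layer}(3), $\Theta_T(v_T)$ is a product of powers of $z_a-z_b$
with $a\in T$, $b\notin T$. The order of the pole along $z_a=z_b$ is the
number of layers containing both $a$ and $b$, minus the number of layers with
$a\in S_1(r)$ and $b\in S_0(r)$. Since $p,q\ge 2$, we have
$\tilde\xi_c^1\le 2<\tilde\xi_{c'}^3$ for all $c,c'$, and also
$\tilde\xi_b^1<\tilde\xi_a^2$ and $\tilde\xi_b^2<\tilde\xi_a^3$. So the two
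numbers are
$$k_a+\min(0,C-1)-\max(0,A-1)\qquad\text{and}\qquad\max(0,B-1).$$
At most one of $A,B,C$ exceeds $1$, because $A+B+C=0$ and $A,B,C\ge-2$.
Therefore the difference of the two numbers is $o(a,b)$. This shows that
$o(a,b)\ge 0$, that $\Theta_T(w_T)=1$ and that $D=\sum_rD(\bn(r))$. In
particular $D$ does not depend on $T$.

Suppose that $\Theta_T(v_{T'})\ne 0$. By Lemma \ref{layer}(2) we have
$|T'\cap S(r)|=|T\cap S(r)|$ for all $r$. On the other hand
$$\sum_r r\,|T'\cap S(r)|=
\sum_{c\in T'}\ \sum_{r=\xi_c^1}^{\xi_c^3+p+q-1}r\ -
\sum_{c\in T'\setminus T}k_c,$$
and the double sum is the same for all transversals $T'$. Comparing with
$T'=T$ we find $\sum_{c\in T'\setminus T}k_c=0$. All $k_c$ are positive, so
$T'=T$. This proves (1).

To prove (2) we distribute $g$ among the layers by the coproduct and apply
Lemma \ref{layer}(1). We find that $\Theta_T(gv)$ is a polynomial in the power
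sums of the $z_c$ over the sets $S_0(r)$ and $S_1(r)$. This polynomial is
homogeneous of degree $e-D$ and does not depend on $T$. Each of the power sums
is a difference of two sums of the form
$$\sum_{c:\ \tilde\xi_c^\kappa\le r}z_c^M=
\sum_{c:\ \xi_c^\kappa\le\ell}z_c^M-\zeta^\kappa_\ell(T)^M,\qquad
\ell=r+1-\phi^\kappa,$$
where the last term is omitted if $\ell\notin\{0,1,2\}$. The right hand side
depends on $T$ only through $\zeta(T)$, and (2) follows.
\end{proof}

We now compare the exponents $o(a,b)$ with those which come from schedules.

\begin{lem}
\label{two}
Let $T=\{1,2,3\}$. For each $a_0\in\{1,2\}$ there is a schedule such that
$$d(a,b)-o(a,b)=
\begin{cases}
1,&\text{if $a=a_0$ and $b\in\{4,\bar 4\}$},\\
1,&\text{if $b=\bar a$},\\
0,&\text{otherwise}.
\end{cases}$$
For $n=6$ the indices with bars are to be ignored.
\end{lem}
\begin{proof}
By $(\ref{weights})$ we have $k_b=k_a+C-A$ and $i_a+j_b=k_a+C-B$. So in the
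three cases of $(\ref{cost})$ the difference $d(a,b)-o(a,b)$ is obtained by
subtracting $A$, $B$ or $C$ respectively from $\max(1,A,B,C)$. The triples
$(A,B,C)$ are listed below, with rows indexed by $a$ and columns by $b$:
{\small
$$\begin{array}{c|ccc|ccc}
&4&5&6&\bar 1&\bar 2&\bar 3\\ \hline
1&(0,1,-1)&(1,-1,0)&(2,0,-2)&(0,0,0)&(1,1,-2)&(2,-1,-1)\\
2&(-1,0,1)&(0,-2,2)&(1,-1,0)&(-1,-1,2)&(0,0,0)&(1,-2,1)\\
3&(-2,2,0)&(-1,0,1)&(0,1,-1)&(-2,1,1)&(-1,2,-1)&(0,0,0)
\end{array}$$}%
We take the following schedules, in which a star denotes a marked index:
\begin{align*}
a_0=1:&\qquad 1,\ \bar 1,\ 5,\ 3^*,\ 4,\ 2,\ 6,\ \bar 2,\ \bar 3;\\
a_0=2:&\qquad 4^*,\ 1,\ \bar 1,\ 5,\ 2,\ 6^*,\ \bar 2^*,\ 3,\ \bar 3.
\end{align*}
For $n=12$ each of $\bar 4,\bar 5,\bar 6$ is placed right after its twin and
is marked if the twin is. The entry to be subtracted is shown in the left
table for $a_0=1$ and in the right table for $a_0=2$:
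$$\begin{array}{c|ccc|ccc}
&4&5&6&\bar 1&\bar 2&\bar 3\\ \hline
1&A&A&A&A&A&A\\
2&C&C&A&C&A&A\\
3&B&C&B&C&B&B
\end{array}
\qquad\qquad
\begin{array}{c|ccc|ccc}
&4&5&6&\bar 1&\bar 2&\bar 3\\ \hline
1&B&A&A&A&A&A\\
2&B&C&A&C&A&A\\
3&B&C&B&C&B&A
\end{array}$$
In the cells $(a_0,4)$ and $(a,\bar a)$ this entry is $0$, while
$\max(1,A,B,C)=1$. In all other cells it is equal to $\max(1,A,B,C)$.
\end{proof}

Summing $(\ref{defo})$ over the first table in the proof we find
$D=9(p+q)-12$ for $n=6$ and $D=27(p+q)-36$ for $n=12$.

\subsection{Six modules}
We are ready to show that the module structure varies.

\begin{theorem}
\label{six}
Let $\g$ be a symmetrizable Kac-Moody algebra, let $0$ and $1$ be adjacent
vertices of its Dynkin diagram, and let $\la_1,\ldots,\la_6$ be dominant
integral weights satisfying $(\ref{weights})$. If the fusion products
$$L(\la_1)(z_1)*\ldots*L(\la_6)(z_6)\quad\text{and}\quad
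L(\la_1)(z'_1)*\ldots*L(\la_6)(z'_6)$$
are isomorphic as $\g[u]$-modules, then
$$\frac{z_1-z_4}{z_2-z_4}=\frac{z'_1-z'_4}{z'_2-z'_4}.$$
\end{theorem}
\begin{proof}
Let $T=\{1,2,3\}$ and $T'=\{4,5,6\}$. By Lemma \ref{two}, Proposition
\ref{sched} and $(\ref{target})$ there are $\Phi_1,\Phi_2\in\mathcal P$ of
degree $D+1$ with $\Xi(\Phi_a)=(z_a-z_4)w_T$. Proposition \ref{oper} gives
elements $g_1,g_2\in\U(\g[u])$ of degree $D+1$, independent of $Z$, such that
\begin{equation}
\label{g1g2}
g_1v\equiv(z_1-z_4)w_T,\qquad g_2v\equiv(z_2-z_4)w_T\pmod{F_D}.
\end{equation}
For $g\in\U(\n^-[u])$ of degree at most $D$ the polynomial $G_g$ of
Proposition \ref{func} is a constant. So by $(\ref{nminus})$ the functional
$\Theta_T-\Theta_{T'}$ vanishes on $F_D$. Its value at $w_T$ is $1$. Hence
$w_T\notin F_D$.

Let $\bar v$ be the cyclic vector of the fusion product. From $(\ref{g1g2})$
we obtain
\begin{equation}
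\label{rel}
g_2\bar v\ne 0,\qquad g_1\bar v=\frac{z_1-z_4}{z_2-z_4}\,g_2\bar v.
\end{equation}
The vector $\bar v$ spans the space of weight $\la_1+\ldots+\la_6$, so an
isomorphism sends it to a nonzero multiple of the other cyclic vector. Since
$g_1$ and $g_2$ do not depend on $Z$, the ratio in $(\ref{rel})$ is an
invariant of the module.
\end{proof}

\begin{cor}
\label{class}
Let $\g$ be a symmetrizable Kac-Moody algebra with a connected Dynkin diagram.
The fusion products of integrable irreducible highest weight $\g$-modules are
all independent of the evaluation points if and only if $\g=\slt$. In
particular Conjecture $3.1$ of \cite{FF} fails for every affine Kac-Moody
algebra.
\end{cor}
\begin{proof}
Independence for finite-dimensional irreducible $\slt$-modules is the theorem
of \cite[Section 2.1]{FL}. In all other cases the diagram has an edge and
Theorem \ref{six} applies.
\end{proof}

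\subsection{Twelve modules}
By the character of a fusion product we mean the collection of dimensions of
the weight spaces of all the quotients $F_e/F_{e-1}$. Let $y_1,\ldots,y_6$ be
nonzero complex numbers with distinct squares. We define a family $Z_t$ of
configurations of twelve points by
$$z_1=t+y_1,\quad z_{\bar 1}=t-y_1,\qquad z_c=y_c,\quad z_{\bar c}=-y_c
\quad(2\le c\le 6).$$
The points are distinct for $t=0$ and for all but finitely many $t$.

\begin{theorem}
\label{twelve}
Let $\g$ and $\la_1,\ldots,\la_6$ be as in Theorem \ref{six}, and consider the
fusion product of twelve modules
$$L(\la_1)(z_1)*L(\la_1)(z_{\bar 1})*\ldots*
L(\la_6)(z_6)*L(\la_6)(z_{\bar 6}).$$
Its character at $Z_0$ differs from its character at $Z_t$ for all but
finitely many $t$. More precisely, let $D=27(p+q)-36$ and
$$\mu=2(\la_1+\ldots+\la_6)-3p\,\al_0-3(q+mp)\,\al_1.$$
Then the subspace of weight $\mu$ in $F_{D+2}$ has strictly smaller dimension
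at $Z_0$ than at $Z_t$ for all but finitely many $t$.
\end{theorem}
\begin{proof}
For an even transversal $T$ put $\epsilon(T)=1$ if $1\in T$ and
$\epsilon(T)=-1$ if $\bar 1\in T$. The vector
$$w(t)=\sum_{T\text{ even}}\epsilon(T)\,w_T\in V$$
has weight $\mu$ and depends polynomially on $t$. We show that it lies in
$F_{D+2}$ for $t\ne 0$ and does not lie there for $t=0$.

Let $T_0=\{1,2,3\}$ and
$$\Delta=(z_1-z_{\bar 1})(z_2-z_{\bar 2})(z_3-z_{\bar 3}),\qquad
\chi(z)=(z-z_4)(z-z_{\bar 4}).$$
By Lemma \ref{two} and Proposition \ref{sched}, for $a_0=1,2$ there is
$\Phi\in\mathcal P$ of degree $D+5$ which vanishes at all labellings except
that of $T_0$, where its value is
$$\Delta\,\chi(z_{a_0})\prod_{a\in T_0,\ b\notin T_0}(z_a-z_b)^{o(a,b)}.$$
Let $\Gamma\simeq(\Z/2\Z)^3$ be the group generated by the transpositions
$(1\,\bar 1)$, $(2\,\bar 2)$, $(3\,\bar 3)$. It permutes the labellings, and
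it permutes the even transversals simply transitively. It acts on $\mathcal P$
by permuting the $z_c$ and fixing all $P_r$ and $Q_r$. For $\tau\in\Gamma$ one
has $(\tau\Phi)(\tau\bl,\tau\bx)=\tau(\Phi(\bl,\bx))$. The sum
$$\Phi'=\sum_{\tau\in\Gamma}\tau(\Phi/\Delta)$$
is obtained from $\Phi$ by three divided differences, so it is an element of
$\mathcal P$ of degree $D+2$. By $(\ref{target})$ and Proposition \ref{oper},
\begin{equation}
\label{sums}
\Xi(\Phi')=\sum_{\tau\in\Gamma}\chi(z_{\tau a_0})\,w_{\tau T_0}\in F_{D+2}.
\end{equation}
At $Z_t$ we have $\chi(z)=z^2-y_4^2$. For $a_0=2$ all coefficients in
$(\ref{sums})$ are equal to $y_2^2-y_4^2\ne 0$. Hence the sum of the $w_T$
over all even $T$ lies in $F_{D+2}$. For $a_0=1$ the coefficient of $w_T$ is
$$t^2+y_1^2-y_4^2+2ty_1\epsilon(T).$$
Therefore $w(t)\in F_{D+2}$ for $t\ne 0$.

Now let $t=0$, so that $z_{\bar c}=-z_c$ for all $c$. Put
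$$\psi(T)=\pm\sum_{c\in T}z_c^{-1},$$
with the sign $+$ for even transversals and $-$ for odd ones. We claim that
\begin{equation}
\label{moment}
\sum_T\psi(T)\,G(\zeta(T))=0
\end{equation}
for each polynomial $G$ of degree at most $2$, where the sum is over all
sixteen transversals. Replacing all indices of $T$ by their twins changes the
signs of $\psi(T)$ and $\zeta(T)$. This proves $(\ref{moment})$ for
homogeneous $G$ of degree $0$ or $2$. Let $G=\zeta^\kappa_\ell$. On the even
transversals this is $z_c$ or $z_{\bar c}$ for one fixed pair of twins,
according to which of the two belongs to $T$. So the even transversals
contribute $8$ to $(\ref{moment})$: the term of $\psi(T)$ coming from this
pair gives $1$ each time, and the other terms cancel. In the same way the odd
transversals contribute $-8$. The claim is proved.

By $(\ref{nminus})$, $(\ref{moment})$ and Proposition \ref{func}(2), the
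functional $\sum_T\psi(T)\Theta_T$ vanishes on $F_{D+2}$. By Proposition
\ref{func}(1), its value at $w(0)$ is
$$\sum_{T\text{ even}}\psi(T)\epsilon(T)=\frac{8}{y_1}\ne 0.$$
Thus $w(0)\notin F_{D+2}$.

The subspace of weight $\mu$ in $F_{D+2}$ lies in a finite-dimensional space
independent of $t$, and it is spanned by vectors $gv$ which depend
polynomially on $t$. Choose some of these vectors which form a basis of the
subspace at $t=0$. Together with $w(t)$ they are linearly independent at
$t=0$, and hence for all but finitely many $t$. For $t\ne 0$ all of them lie
in $F_{D+2}$. This gives the required inequality.
\end{proof}

Each $F_e$ is a $\g$-submodule of $V$, so the filtration passes to the spaces
of multiplicities of the irreducible summands. The graded dimensions of these
spaces are the generalized Kostka polynomials of \cite[Section 1.2]{FL} in
finite type, and the deformed coset characters discussed in \cite{FF} in
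affine type. They determine the character of the fusion product. We therefore
obtain the following statement.

\begin{cor}
For every simple Lie algebra other than $\slt$, and for every affine Kac-Moody
algebra, the graded multiplicities in fusion products of integrable
irreducible modules depend in general on the evaluation points.
\end{cor}

\end{document}
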